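# Mildly mixing counterexamples to Furstenberg's measure problem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Host, Maass and Martínez proved that a shift-ergodic measure which is invariant under the XOR automaton and has positive entropy is uniform. Whether "positive entropy" can be replaced by "non-atomic" is the characteristic-$p$ form of Furstenberg's $\times2,\times3$ problem. We show that it cannot. There is a continuum of fully supported invariant measures that are mildly mixing for both maps. Their correlations are small outside a set of times of polylogarithmic size, whereas true mixing forces rigidity. The construction works over every global function field.

## 1. The problem and the results

Furstenberg asked whether Lebesgue measure is the only non-atomic probability measure on $\mathbb R/\mathbb Z$ invariant under multiplication by $2$ and by $3$. Rudolph [Ru] proved this for jointly ergodic measures of positive entropy.

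Replacing $2,3\in\mathbb Z$ by $t,1+t\in\mathbb F_2[t]$ gives the shift $\sigma$ and the XOR automaton $F=1+\sigma$ on $\mathbb F_2^{\mathbb Z}$. This is Ledrappier's system. It is the basic example of an *irreducible* algebraic action, one in which every proper closed invariant subgroup is finite.

### Previous results

I quote the literature from memory.

* **Rigidity with positive entropy.** If $\mu$ is $(\sigma,F)$-invariant and $\sigma$-ergodic, and $h_\mu(F)>0$, then $\mu$ is uniform [HMM]. Einsiedler [E], Pivato [P] and Sablik [Sa] proved related theorems for more general systems. All assume positive entropy and some ergodicity beyond that of the joint action.
* **Examples with periodic structure.** An extra ergodicity assumption is necessary. Kitchens and Schmidt [KS], Einsiedler [E] and Silberger [Si] constructed exotic invariant sets and measures, and Einsiedler obtained uncountably many. These are assembled from pieces invariant under proper finite-index subgroups of the acting group, and are not totally ergodic.
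* **Measures invariant under one map.** Hellouin de Menibus, Salo and Törmä [HST] constructed a fully supported $\sigma$-ergodic $\mu$ with $F^n\mu\to\delta_0$. On the circle, Badea and Grivaux [BG] found non-atomic $\times2$-invariant measures whose images under $\times3^n$ do not converge to Lebesgue measure. Neither construction gives joint invariance.

This leaves the following question, which [HST] does not consider.

> **Problem.** Must a non-atomic $(\sigma,F)$-invariant measure be uniform if it is $\sigma$-ergodic? What if it is totally ergodic, or weakly mixing? Does such a statement hold for any irreducible mixing action on a totally disconnected group?

To my knowledge all of these questions were open. We answer them all negatively. We make no claim about the original problem on the circle.

### New results

A measure-preserving map $T$ is *mildly mixing* if
$$\liminf_{n\to\infty}\mu(A\triangle T^{-n}A)>0\quad\text{whenever }0<\mu(A)<1.$$
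Mild mixing implies weak mixing, and hence ergodicity of all powers.

Let $\|\cdot\|$ denote sup-norm distance to $\mathbb Z^m$. For a fixed prime $p$ and $v\in\mathbb Z^m$, put
$$c(v)=\sum_{a\ge1}\|v/p^a\|.$$
Call $E\subset\mathbb Z^m$ **sparse** if $\sup_{v\in E}c(hv)<\infty$ for some integer $h\ge1$. The powers of $p$ are the model example. By Lemma 1 below, a sparse set has only $O((\log N)^W)$ points in $[-N,N]^m$, for some $W$.

For a countable abelian group $M$, write $\widehat M$ for its compact dual and $\hat\mu(f)=\int\chi(f)\,d\mu(\chi)$. If multiplication by $g$ preserves $M$, put $(T_g\chi)(f)=\chi(gf)$.

**Theorem.** *Let $K$ be a finite extension of $\mathbb F_p(t)$, and let $G\le K^\times$ be finitely generated. Let $M\neq0$ be an additive subgroup of the subring $\mathbb F_p[G]\subset K$. Suppose that $G_M=\{g\in G:gM\subset M\}$ contains an element of infinite order.*

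*Then there are a function $\psi:M\to[0,\infty)$, vanishing exactly at $0$, and probability measures $(\mu_s)_{s>0}$ on $\widehat M$ with $\hat\mu_s=e^{-s\psi}$, such that:*

1. *Each $\mu_s$ is $T_g$-invariant for every $g\in G_M$.*
2. *Let $v\mapsto g^v$ be an injective homomorphism $\mathbb Z^m\to G$. For all Borel sets $A,B$ and all $\varepsilon>0$, the following set is sparse:*
$$\{v:\ g^v\in G_M,\ \ |\mu_s(A\cap T_{g^v}^{-1}B)-\mu_s(A)\mu_s(B)|>\varepsilon\}.$$
3. *For every $g\in G_M$ of infinite order, $T_g$ is mildly mixing for $\mu_s$.*
4. *The $\mu_s$ are non-atomic and fully supported. They are singular to each other and to Haar measure.*

The formula for $\hat\mu_s$ shows that these measures form a continuous path from $\delta_0$ (as $s\to0$) to Haar measure (as $s\to\infty$).

**Corollary A.** *Let $F_1,\dots,F_m$ be nonzero linear cellular automata on $\mathbb F_p^{\mathbb Z}$. There is a continuum of non-atomic, fully supported measures invariant under $\sigma,F_1,\dots,F_m$ and mildly mixing for every non-scalar composition of these maps. For XOR, the density of ones can be any number in $(0,1/2)$.*

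**Corollary B.** *Any finitely many nonconstant polynomials, acting by multiplication on $\mathbb F_p((1/t))/\mathbb F_p[t]$, share a continuum of non-atomic, fully supported invariant measures that are mildly mixing for each of them.*

**Corollary C.** *Let $\alpha$ be a mixing $\mathbb Z^m$-action by automorphisms of an infinite, totally disconnected, compact abelian group $X$. Suppose that $\alpha$ is expansive or irreducible. Then there is a continuum of non-atomic invariant measures that are mildly mixing for every $\alpha^v$ with $v\neq0$, none of which is Haar measure on a coset. If $\alpha$ is irreducible, they have full support.*

## 2. The idea

The construction in [HST] picks a random odometer hierarchy and adapts the configuration to it, so that the Frobenius identity $F^{2^k}=1+\sigma^{2^k}$ makes the orbit mostly zero. We apply this idea to an odometer in *space-time*.

Choose a phase $(a,b)$ modulo $2^k$. At time $b$, put fair random bits on $a+2^k\mathbb Z$ and zeros elsewhere. By the Frobenius identity this distribution recurs every $2^k$ steps. In between, the ones lie in Sierpiński triangles covering a proportion $(3/4)^k$ of space-time. A uniformly random phase gives an invariant measure, but the phase obstructs weak mixing.

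The new step is to add together about $s(4/3)^k$ independent layers with independent phases, and let $k\to\infty$. For XOR the result is
$$\hat\mu_s(f)=\exp\Big(-s\lim_{k\to\infty}3^{-k}\sum_{b=0}^{2^k-1}\operatorname{wt}\big((1+t)^bf\big)\Big),$$
where $\operatorname{wt}$ counts nonzero coefficients. Two sites are correlated only through layers that can affect both, and we show that such layers are rare for almost all displacements.

This section is only motivation, and the proof does not rely on it. Three other known ideas enter. Superposing many sparse layers is the Poisson construction of infinitely divisible processes (Maruyama; see [Ro]). Finite spaces stable under Cartier operators come from Christol's theorem, in the geometric form due to Speyer and Bridy [B]. Logarithmically small exceptional sets appear in the study of higher-order mixing of Haar measure in [ABB].

## 3. Sparse sets

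**Lemma 1.**

(a) *Sparseness is preserved by subsets, finite unions, translations, and preimages under injective homomorphisms $\mathbb Z^m\to\mathbb Z^d$.*

(b) *A sparse set has $O((\log N)^W)$ points in $[-N,N]^m$, for some $W$.*

(c) *A sparse subset of $\mathbb Z$ cannot contain all finite sums of distinct terms of an infinite sequence of positive integers.*

(d) *Let $q=p^r$ and $w_q(v)=\#\{a\ge1:\|v/q^a\|\ge1/(2q)\}$. Then $c(v)\le rq\,w_q(v)$.*

*Proof.* (a) The function $c$ is finite and subadditive, which handles unions and translations. If $\iota$ is an injective homomorphism, there are an integer matrix $J$ and an integer $h'\geq1$ with $J\iota=h'\,\mathrm{id}$. Then $c(hh'v)\le C_J\,c(h\iota v)$ for a constant $C_J$.

(b) Suppose $c(v)\le B$. At most $W=\lfloor2pB\rfloor$ indices $a$ satisfy $\|v/p^a\|\ge1/(2p)$. On the torus, $v/p^a$ is one of the $p^m$ preimages of $v/p^{a-1}$ under multiplication by $p$. At most one of these preimages has norm less than $1/(2p)$. Hence there are at most $(1+kp^m)^W$ possibilities for $v$ modulo $p^k$. Apply this to $hv$, with $k$ the least integer such that $p^k>2hN$.

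(c) After multiplying the sequence by $h$, it suffices to show that $c$ is unbounded on its finite sums. Let $n$ be a finite sum and let $b$ be large. By pigeonhole, some nonempty sum $n'$ of later terms is divisible by $p^b$. Let $j\ge b$ be the $p$-adic valuation of $n'$. Keeping only the indices $a\le b$ and $a=j+1$ gives
$$c(n+n')\ge\sum_{a\le b}\|n/p^a\|+\frac1p-\frac n{p^{b+1}}\ge c(n)+\frac1{2p}$$
for large $b$. Now iterate.

(d) Put $x_a=\|v/q^a\|$, so that $x_0=0$. If $x_a<1/(2q)$, then $x_a=x_{a-1}/q$. Thus $x_a=0$ before the first index counted by $w_q(v)$. Each counted index, together with the uncounted indices immediately following it, contributes at most $\frac12\sum_{i\ge0}q^{-i}\le1$ to $\sum_a x_a$. So $\sum_a x_a\le w_q(v)$. Finally, $\|v/p^j\|\le qx_a$ for $r(a-1)<j\le ra$. ∎

## 4. A finite automaton over the odometer

### Standard facts

Let $\mathbb F$ be the finite field of constants of $K$. Let $\Omega$ be the one-dimensional $K$-space of differentials. For a place $P$, put $o_P(\omega)=\operatorname{ord}_P(\omega)+1$. We use the following textbook facts (see [St], [R]).

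**(F1)** We have $[K:K^{p^k}]=p^k$. If $g\notin K^p$, the powers of $g$ span $K$ over $K^{p^k}$.

**(F2)** The Cartier operator $C:\Omega\to\Omega$ is additive and surjective, and $C(f^p\omega)=fC(\omega)$. For a uniformizer $\pi$ at any place $P$,
$$C\Big(\sum_{i=0}^{p-1}f_i^p\pi^i\,\frac{d\pi}\pi\Big)=f_0\frac{d\pi}\pi .$$
Consequently $o_P(C\omega)\ge o_P(\omega)/p$. In particular, $C$ preserves the condition $o_P\ge1$.

**(F3)** For a divisor $D$, the space $\{\omega:\operatorname{div}\omega\ge-D\}$ is finite. It is nonzero when $\deg D$ is large.

**(F4)** Every divisor of degree zero has a positive multiple that is principal. For a finite nonempty set $S$ of places, the group of $S$-units is isomorphic to $\mathbb F^\times\times\mathbb Z^{|S|-1}$.

By (F2), multiplying $\omega$ by a nonzero $p^k$-th power does not affect whether $C^k\omega=0$. This applies in particular to nonzero constants.

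### Enlarging the group

Fix a place $P_0$, and consider the finite space
$$V_0=\{\omega:\ o_{P_0}(\omega)\ge0,\ \ o_P(\omega)\ge1\text{ for }P\ne P_0\}.$$
Choose $a_0$ with $p^{a_0}>\dim_{\mathbb F_p}V_0$. For each $\omega$, the kernel of $f\mapsto C^{a_0}(f\omega)$ is a $K^{p^{a_0}}$-subspace of $K$ of codimension at most one. Intersecting these kernels over a basis of $V_0$, we find $\xi\in K^\times$ with
$$C^{a_0}(\xi V_0)=0.\tag{1}$$

Choose a finite set $S$ of at least two places, containing $P_0$, such that $\xi$ and all elements of $G$ are $S$-units. Write the group of $S$-units as
$$U=\mathbb F^\times\times\{u^v:v\in\mathbb Z^d\},\qquad u^v=u_1^{v_1}\cdots u_d^{v_d},\qquad d=|S|-1.$$
Let $R=\mathbb F_p[U]\subset K$. Then $M\subset R$. We will construct the measures on $\widehat R$ and project them to $\widehat M$.

**Lemma 2.** *Let $n\in\mathbb Z^d\setminus p\mathbb Z^d$, $z\in\mathbb Z^d$, $k\geq 0$ and $\omega\neq0$. Then $C^k(u^{z+jn}\omega)\neq0$ for some integer $j$.*

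*Proof.* A $p$-th root of $u^n$ in $K$ would be an $S$-unit, which would force $n\in p\mathbb Z^d$. So by (F1) the differentials $u^{z+jn}\omega$ span $\Omega$ over $K^{p^k}$. If $C^k$ killed all of them, it would vanish identically, contradicting surjectivity. ∎

**Lemma 3.** *There are $r\ge1$ and a finite nonzero $\mathbb F_p$-subspace $V\subset\Omega$ with the following properties. Put $q=p^r$ and $I_k=\{0,\dots,q^k-1\}^d$, and define*
$$A_{k,z}\,\omega=C^{rk}(u^z\omega)\qquad(z\in I_k).$$

(i) *$A_{k,z}V\subset V$ for all $k$ and $z\in I_k$.*

(ii) *There is $\delta\ge1$ such that $\{A_{\delta,z}\omega:z\in I_\delta\}$ spans $V$ for every nonzero $\omega\in V$.*

(iii) *$A_{k,z}V=0$ for some $k\ge1$ and $z\in I_k$.*

*Proof.* Take an integer $B\ge\max_{P\in S}\sum_i|\operatorname{ord}_Pu_i|$ so large that the finite space
$$V_1=\{\omega:\ o_P(\omega)\ge-B\text{ for }P\in S,\ \ o_P(\omega)\ge1\text{ for }P\notin S\}$$
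is nonzero. For $e\in\{0,\dots,p-1\}^d$ and $\omega\in V_1$, we have $o_P(u^e\omega)\ge-pB$ for $P\in S$. Hence $C(u^eV_1)\subset V_1$ by (F2).

For a subspace $Y\subset V_1$, put $\Phi(Y)=\sum_eC(u^eY)$. Then
$$\Phi^k(Y)=\sum_{z\in\{0,\dots,p^k-1\}^d}C^k(u^zY).$$
The map $\Phi$ preserves inclusions. By Lemma 2 it maps the finite set of nonzero subspaces of $V_1$ into itself. Among the nonzero $\Phi$-periodic subspaces choose $V$ of least dimension, and let $r$ be a period. This gives (i).

Let $0\neq\omega\in V$. For all large $k$, the subspace $\Phi^{rk}(\mathbb F_p\omega)\subset V$ is nonzero and periodic, so it equals $V$. Since $V$ is finite, (ii) follows.

By (F4) there is an $S$-unit $g$ with $\operatorname{ord}_Pg>B$ for all $P\in S\setminus\{P_0\}$. On $gV_1$ we have $o_P\ge1$ for all $P\ne P_0$, and $o_{P_0}$ is bounded below. By (F2) and integrality of orders, $C^b(gV_1)\subset V_0$ for large $b$. Then (1) gives
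$$C^{a_0+b}(\xi^{p^b}gV_1)=0.$$
The $S$-unit $\xi^{p^b}g$ is a constant times some $u^z$. Choose $k\geq1$ with $rk\ge a_0+b$ and reduce $z$ modulo $q^k$. This proves (iii). ∎

### Live words

Identify $I_k$ with $(\mathbb Z/q^k\mathbb Z)^d$. Identify it also with the words of length $k$ over the alphabet $I_1$, using base-$q$ expansion with the least significant digit first, in position $0$.

Write $A_z$ for the map attached to a word $z$. By (F2), concatenation satisfies $A_{zy}=A_yA_z$. Call $z$ **live** if $A_zV\neq0$, and **dead** otherwise. Lemma 3 gives three facts:

* Subwords of live words are live.
* A dead word exists.
* $(*)$ If $0\neq\omega\in V$ and $y$ is live, then $A_{xy}\omega\ne0$ for some word $x$ of length $\delta$.

For XOR one can take $u=(t,1+t)$, $q=2$ and $V=\mathbb F_2\,dt$. The live words are then those that avoid the digit $(0,0)$.

Fix $0\ne\omega_0\in V$. For $f\in R$, define
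$$L_k(f)=\{z\in(\mathbb Z/q^k\mathbb Z)^d:\ C^{rk}(u^zf\omega_0)\neq0\},\qquad L_k=L_k(1).$$
The condition does not depend on the representative of $z$. The set $L_k$ consists of live words, and it is nonempty by Lemma 2. For $\gamma\in\mathbb F^\times$ and $v\in\mathbb Z^d$, we have
$$L_k(\gamma u^vf)=L_k(f)-v,\tag{2}$$
$$L_k(f)\,\triangle\,L_k(f')\ \subset\ L_k(f+f')\ \subset\ L_k(f)\cup L_k(f').\tag{3}$$

## 5. The overlap estimate

Define
$$\rho(v)=\limsup_{k\to\infty}\frac{|L_k\cap(L_k-v)|}{|L_k|}.$$

**Proposition 4.** *For every $\varepsilon>0$, the set $\{v\in\mathbb Z^d:\rho(v)>\varepsilon\}$ is sparse.*

We need one probabilistic lemma and one geometric lemma.

**Lemma 5.** *Let $y$ be a live word of length $\ell$, let $b\geq 0$, and let $k\ge b+2\delta+\ell$. Choose $z$ uniformly from $L_k$. Conditionally on any possible value of its first $b$ digits, the digits in positions $b+\delta,\dots,b+\delta+\ell-1$ spell $y$ with probability at least $q^{-d(2\delta+\ell)}$.*

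*Proof.* Let $\lambda_j$ be the number of live words of length $j$. Then $\lambda_{j+i}\le q^{di}\lambda_j$. For $0\neq\omega\in V$, let $n_j(\omega)$ be the number of words $x$ of length $j$ with $A_x\omega\ne0$. By $(*)$,
$$\lambda_{j-\delta}\le n_j(\omega)\le\lambda_j\qquad(j\ge\delta).$$

The given prefix sends $\omega_0$ to some nonzero $\omega\in V$. The rest of $z$ is uniform among $n_{k-b}(\omega)\le\lambda_{k-b}$ words. Choose $x$ of length $\delta$ with $A_{xy}\omega\ne0$. The number of continuations that begin with $xy$ is
$$n_{k-b-\delta-\ell}(A_{xy}\omega)\ \ge\ \lambda_{k-b-2\delta-\ell}\ \ge\ q^{-d(2\delta+\ell)}\lambda_{k-b}.\qquad∎$$

To a word $z$ of length $k$ attach the closed cube
$$Q(z)=q^{-k}(z+[0,1]^d)\subset\mathbb T^d=\mathbb R^d/\mathbb Z^d.$$
Let $Z_k$ be the union of the cubes of the live words of length $k$. Since $Q(xy)\subset Q(y)$ and subwords of live words are live, $Z_{k+1}\subset Z_k$. Put $Z=\bigcap_kZ_k$.

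By $(*)$, every live cube contains a smaller live cube. By compactness, **every live cube meets $Z$**.

Let $H=\{\tau\in\mathbb T^d:Z+\tau\subset Z\}$. This is a closed subsemigroup of a compact group, and therefore a subgroup.

**Lemma 6.** *The group $H$ is finite.*

*Proof.* An infinite closed subgroup of $\mathbb T^d$ contains a circle $\{\theta n:\theta\in\mathbb R\}$ with $n\in\mathbb Z^d$ primitive. Suppose that $H$ contains such a circle.

The interior of the cube of a dead word is disjoint from $Z$. Choose a word $z$, of some length $k$, whose cube lies in that interior. By Lemma 2, the word $z+jn$ modulo $q^k$ is live for some $j$. So its cube $Q(z)+jn/q^k$ meets $Z$. Since $-jn/q^k\in H$, the cube $Q(z)$ also meets $Z$, a contradiction. ∎

*Proof of Proposition 4.* Let $h=|H|$. The compact set
$$\Theta=\{\tau\in\mathbb T^d:\|h\tau\|\ge1/(2q)\}$$
is disjoint from $H$. The continuous function $\tau\mapsto\max_{\zeta\in Z}\operatorname{dist}(\zeta+\tau,Z)$ is therefore positive on $\Theta$. Fix $\ell\ge1$ such that it exceeds $2q^{-\ell}$ throughout $\Theta$.

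For $\tau\in\Theta$, choose a maximizing point $\zeta$ and a live word $y(\tau)$ of length $\ell$ whose cube contains $\zeta$. This cube has diameter at most $q^{-\ell}$, and every point of $Z_\ell$ is within $q^{-\ell}$ of $Z$. Hence
$$\big(Q(y(\tau))+\tau\big)\cap Z_\ell=\varnothing.\tag{4}$$

Fix $v\in\mathbb Z^d$, and call an index $a\geq1$ *good* if $v/q^a\in\Theta$. There are exactly $w_q(hv)$ good indices.

For $\ell\le a\le k$ and $z\in I_k$, the point $z/q^a\in\mathbb T^d$ lies in the cube of the subword of $z$ in positions $a-\ell,\dots,a-1$. Suppose that $a$ is good and that this subword is $y(v/q^a)$. Then (4) gives $(z+v)/q^a\notin Z_\ell$. So the corresponding subword of $z+v$ is dead, and $z+v\notin L_k$.

Take the good indices in a most popular residue class modulo $\ell+\delta$, and discard the smallest, if there is one. This leaves good indices $a_1<\dots<a_J$ with
$$a_1\ge\ell+\delta,\qquad a_{i+1}-a_i\ge\ell+\delta,\qquad J\ge\frac{w_q(hv)}{\ell+\delta}-1.$$

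Let $k$ be large and let $z$ be uniform in $L_k$. If $z+v\in L_k$, then for each $i$ the word $z$ fails to show $y(v/q^{a_i})$ in positions $a_i-\ell,\dots,a_i-1$. The failures for indices before $i$ are determined by the first $b=a_i-\ell-\delta$ digits. Applying Lemma 5 successively gives
$$\rho(v)\le\big(1-q^{-d(2\delta+\ell)}\big)^{w_q(hv)/(\ell+\delta)-1}.$$
Thus $w_q(hv)$ is bounded on $\{\rho>\varepsilon\}$. Lemma 1(d) finishes the proof. ∎

## 6. Proof of the Theorem

**Step 1: construction and invariance.** Every $f\in R$ is a finite sum of elements of $U$. By (2) and (3), the ratio $|L_k(f)|/|L_k|$ is at most the number of summands. Since $R$ is countable, there is a subsequence of integers $k$ along which
$$\psi(f)=\lim\frac{|L_k(f)|}{|L_k|}$$
exists for all $f\in R$. This function satisfies
$$\psi(0)=0,\qquad\psi(1)=1,\qquad\psi(f+f')\le\psi(f)+\psi(f'),\qquad\psi(gf)=\psi(f)\quad(g\in U).$$

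For $z\in I_k$, the set $N_{k,z}=\{f\in R:z\notin L_k(f)\}$ is an additive subgroup. Let $m_{k,z}$ be Haar measure on its annihilator in $\widehat R$. The Fourier transform of $m_{k,z}$ is the indicator function of $N_{k,z}$.

Put $\theta_k=e^{-s/|L_k|}$. The convolution, over all $z\in I_k$, of the probability measures
$$\theta_k\delta_0+(1-\theta_k)m_{k,z}$$
has Fourier transform $f\mapsto\exp(-s|L_k(f)|/|L_k|)$. Along our subsequence these convolutions therefore converge weak-* to a probability measure $\nu_s$ on $\widehat R$ with $\hat\nu_s=e^{-s\psi}$. Since $\psi$ is $U$-invariant, so is $\nu_s$.

**Step 2: correlations.** Write $f=\sum_i\gamma_iu^{a_i}$ and $f'=\sum_j\gamma_j'u^{b_j}$, with nonzero constant coefficients and exponents in $\mathbb Z^d$. Let $g=\gamma u^v\in U$. By (3),
$$0\le|L_k(f)|+|L_k(gf')|-|L_k(f+gf')|\le2\,|L_k(f)\cap L_k(gf')|.$$
By (2) and (3), the last intersection is contained in $\bigcup_{i,j}(L_k-a_i)\cap(L_k-v-b_j)$. Therefore
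$$0\le\psi(f)+\psi(f')-\psi(f+gf')\le2\sum_{i,j}\rho(v+b_j-a_i),\tag{5}$$
and so
$$|\hat\nu_s(f+gf')-\hat\nu_s(f)\hat\nu_s(f')|\le2s\sum_{i,j}\rho(v+b_j-a_i).$$

By Proposition 4 and Lemma 1(a), for any two characters $\varphi,\varphi'$ of $\widehat R$ and any $\varepsilon>0$, the set
$$\Big\{v:\ \max_{\gamma\in\mathbb F^\times}\Big|\int\varphi\cdot(\varphi'\circ T_{\gamma u^v})\,d\nu_s-\int\varphi\,d\nu_s\int\varphi'\,d\nu_s\Big|>\varepsilon\Big\}$$
is sparse. Bilinearity extends this to trigonometric polynomials. Approximation extends it to all $\varphi,\varphi'\in L^2(\nu_s)$, because invariance makes the approximation error uniform in $v$ and $\gamma$.

An injective homomorphism $\mathbb Z^m\to U$ remains injective modulo the finite group $\mathbb F^\times$. Lemma 1(a) now gives assertion 2 for $\nu_s$.

**Step 3: mild mixing.** Let $g\in U$ have infinite order, and put $T=T_g$. Suppose that a set $A$ of measure $a\in(0,1)$ violates mild mixing. Put $\varepsilon=(a-a^2)/2$, and choose positive integers $n_1<n_2<\cdots$ with
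$$\sum_i\nu_s(A\triangle T^{-n_i}A)<\varepsilon.$$
By the triangle inequality, every finite sum $n$ of distinct $n_i$ satisfies
$$\nu_s(A\cap T^{-n}A)>a-\varepsilon=a^2+\varepsilon.$$
This contradicts Step 2 and Lemma 1(c).

**Step 4: $\psi$ vanishes only at zero.** By subadditivity and invariance, $\mathfrak a=\{f:\psi(f)=0\}$ is an ideal of $R$. Suppose it is nonzero. The ring $R$ is a finitely generated $\mathbb F_p$-domain of dimension one, so $R/\mathfrak a$ is finite. Hence $u^v-1\in\mathfrak a$ for all $v$ in a finite-index subgroup of $\mathbb Z^d$.

For these $v$, inequality (5) with $f=-1$ and $f'=1$ gives $\rho(v)\ge1$. A finite-index subgroup is not sparse, by Lemma 1(b). This contradicts Proposition 4.

**Step 5: full support.** It suffices to show that, for every finite additive subgroup $E\subset R$, the image $\nu_s^E$ of $\nu_s$ on $\widehat E$ has full support.

Fourier inversion gives $\nu_s^E(\{0\})=|E|^{-1}\sum_{f\in E}e^{-s\psi(f)}>0$. The support also generates $\widehat E$. Otherwise some nonzero $f\in E$ would annihilate it and have Fourier coefficient $1$, contrary to Step 4.

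Both statements hold for every $s>0$. With $n=|E|$ we have $\nu_s^E=(\nu_{s/n}^E)^{*n}$. In a group of order $n$, the $n$-fold sumset of a generating set containing $0$ is the whole group. So $\nu_s^E$ has full support.

**Step 6: passing to $M$.** Let $\mu_s$ be the image of $\nu_s$ under the restriction map $\widehat R\to\widehat M$. This map is a continuous surjection, and it commutes with $T_g$ for $g\in G_M$. Thus $\hat\mu_s=e^{-s\psi}$ on $M$, and assertions 1–3 and full support pass to $\mu_s$.

Fix $g\in G_M$ of infinite order. A weakly mixing measure with an atom is a point mass, so $\mu_s$ is non-atomic. Haar measure is also $T_g$-invariant and ergodic, because multiplication by $g$ is injective and has no finite orbit on $M\setminus\{0\}$.

By Step 4, the measures $\mu_s$ and Haar measure have pairwise distinct Fourier transforms. Distinct ergodic measures are mutually singular. This proves assertion 4 and the Theorem. ∎

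## 7. Proofs of the corollaries

**Corollary A.** The dual of $\mathbb F_p^{\mathbb Z}$ is $M=\mathbb F_p[t^{\pm1}]$. We have $\sigma=T_t$ and $F_i=T_{f_i}$ for nonzero $f_i\in M$. Apply the Theorem with $K=\mathbb F_p(t)$ and $G=\langle t,f_1,\dots,f_m\rangle$. The only elements of finite order in $K^\times$ are scalars. For $p=2$,
$$\mu_s(x_0=1)=\tfrac12\big(1-e^{-s\psi(1)}\big),$$
which takes every value in $(0,1/2)$. ∎

**Corollary B.** The dual group is $M=\mathbb F_p[t]$. Let $G$ be generated by $t$ and the given polynomials. ∎

**Corollary C.** The dual $N$ of $X$ is a torsion group and a module over $\Lambda=\mathbb Z[x_1^{\pm1},\dots,x_m^{\pm1}]$. It is finitely generated. For expansive actions this is standard [Sc], and for irreducible actions any nonzero cyclic submodule has finite index.

Choose an associated prime $\mathfrak p$ of $N$. The domain $R_0=\Lambda/\mathfrak p$ has some characteristic $p>0$. By mixing, no monomial $x^v$ with $v\ne0$ is a root of unity in $R_0$.

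We first specialize $R_0$ to a curve. Inside an algebraic closure of its fraction field, form the field generated by $R_0$ and $\overline{\mathbb F}_p$. Let $\mathcal W$ be a normal projective variety over $\overline{\mathbb F}_p$ with this function field. Let $D_1,\dots,D_n$ be the prime divisors along which some $x_i$ has a zero or a pole. Choose closed points $y_j\in D_j$ lying on no other $D_i$, and a closed point $y_0$ lying on none of them.

Any finite set of closed points of a positive-dimensional irreducible projective variety over an algebraically closed field lies on an irreducible curve. This is a standard consequence of Bertini's theorem (see [CP]). Take such a curve through $y_0,\dots,y_n$.

The $x_i$ are units at $y_0$, so restriction to the curve defines a ring homomorphism on $R_0$. For $v\ne0$, the nonconstant function $x^v$ has a zero along some $D_j$. By normality it is regular at $y_j$ and vanishes there, while it is nonzero at $y_0$. Its restriction to the curve is therefore nonconstant. So the restricted functions generate over $\mathbb F_p$ a global function field $K$, in which every $x^v$ with $v\ne0$ has infinite order.

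The kernel of $\Lambda\to K$ contains $\mathfrak p$, so it lies in the support of $N$. Nakayama's lemma gives $N\otimes_\Lambda K\ne0$. Hence there is a nonzero $\Lambda$-homomorphism $N\to K$. Let $M$ be its image. Let $G$ be generated by the images of the $x_i$ and by finitely many nonzero module generators of $M$.

The Theorem applies to $\widehat M$, which is an infinite closed invariant subgroup of $X$. It equals $X$ if $\alpha$ is irreducible. The resulting measures have Fourier coefficients strictly between $0$ and $1$, so none is Haar measure on a coset. ∎

## 8. Sharpness

The following observations are not new, but they show that three natural strengthenings of the Theorem are false.

**Mild mixing cannot be improved to mixing.** Let $\mu$ be invariant under $\sigma$ and XOR, and mixing for $\sigma$. Then
$$\hat\mu(f)=\hat\mu\big((1+t)^{2^k}f\big)=\hat\mu\big(f+t^{2^k}f\big)\longrightarrow\hat\mu(f)^2 .$$
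So $\hat\mu$ takes only the values $0$ and $1$, and is the indicator of an ideal of $\mathbb F_2[t^{\pm1}]$. If the ideal is zero, $\mu$ is uniform. Otherwise $\mu$ has finite support, and mixing and invariance force $\mu=\delta_0$. Thus the sparse exceptional sets in assertion 2 cannot in general be taken finite.

**The entropy cannot be made positive.** By the theorem of [HMM] stated in §1, our XOR-invariant measures have $h_{\mu_s}(F)=0$, as every $\sigma$-ergodic counterexample must.

**Finite generation cannot simply be dropped.** If a measure on $\mathbb F_p^{\mathbb Z}$ is invariant under all nonzero linear cellular automata, its Fourier transform equals a constant $\beta$ away from $0$. If it is also $\sigma$-ergodic, averaging $\hat\mu(1+t^n)$ over $n$ gives $\beta=\beta^2$. The measure is then uniform or $\delta_0$.
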